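# Deterministic Gossiping in Radio Networks Takes Near-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic protocol that completes gossiping (all-to-all communication) in $n(\log n)^{O(1)}$ rounds in every strongly connected directed radio network of unknown topology. The model is the standard one: labels from a range of size $O(n)$, unrestricted message size, and no collision detection. The best previous bound, from 2004, was $\tilde O(n^{4/3})$. Ours is optimal up to a polylogarithmic factor, even among randomized protocols.

The protocol does not need strong connectivity. In any directed network it delivers every message to every node reachable from the message's origin. It therefore also improves the bound for information gathering from $\tilde O(n^{3/2})$ to $\tilde O(n)$.

## 1. Introduction

Wireless dissemination protocols use randomness to cope with collisions. Lanotte, Merro and Tini [12] quantify this for probabilistic gossip protocols. In their two-sender example with forwarding probability $p$, collisions lower the delivery guarantee from $2p-p^2$ to $2p-2p^2$, and random delays raise it back to $2p-\frac32p^2$.

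Behind such calculations lies a general question. *In a large unknown network, how much time does guaranteed delivery take in the presence of collisions, and how much does randomness help?*

Near-linear deterministic protocols are known for a single message [5, 7] and for symmetric links [9]. For all-to-all communication over arbitrary links, a polynomial gap has remained. We close it.

### The model

We use the ad hoc radio network model of [2, 3, 5, 14].

- The network is a directed graph $G=(V,E)$ without loops.
- Nodes have distinct labels in $[n]=\{1,\dots,n\}$, and we identify nodes with their labels. The standard assumption is $n=O(|V|)$.
- Initially a node knows only $n$, its label, and its own message, called its *rumor*.
- All nodes start together and work in synchronous rounds. In each round a node either listens or transmits a message of unrestricted size.
- A listening node receives a message if and only if exactly one of its in-neighbours transmits. A collision is indistinguishable from silence, and there are no acknowledgements.

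In *gossiping*, $G$ is strongly connected and every node must learn every rumor. In *information gathering*, a target node that is reachable from all nodes must learn every rumor.

### Previous results

The notation $\tilde O$ hides polylogarithmic factors. Chrobak, Gąsieniec and Rytter [5] gave the first subquadratic deterministic gossiping protocol, with time $\tilde O(n^{3/2})$. The best deterministic bounds before this paper were as follows.

| Problem | Bound | Source |
|---|---|---|
| Gossiping | $\tilde O(n^{4/3})$ | Gąsieniec, Radzik and Xin, 2004 [10] |
| Gossiping with $m$ edges | $\tilde O((mn)^{3/5})$ | Wu and Chrobak, 2026 [14] |
| Gossiping in $\Delta$-regular graphs | $\tilde O(\Delta^{1/2}n)$ | Wu and Chrobak, 2026 [14] |
| Gathering, even in acyclic graphs | $\tilde O(n^{3/2})$ | Chrobak, Costello and Gąsieniec [3] |
| Gathering in trees | $O(n)$ | Chrobak, Costello, Gąsieniec and Kowalski [4] |

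Randomized gossiping takes $O(n\log^2 n)$ rounds [8]. The best deterministic lower bound is $\Omega(n\log n)$ [6]. Closing the gap for deterministic gossiping is described as a central open problem in [4] and again in [14].

### The new result

**Theorem 1.** *There is a deterministic protocol that runs for $O(n\log^{16}n)$ rounds and has the following property. In every directed network $G$ with labels in $[n]$, each node $y$ learns the rumor of every node $x$ from which $y$ is reachable.*

Thus deterministic gossiping and information gathering both have complexity $\tilde\Theta(n)$. The centre of a bidirected star needs $n-1$ rounds to hear all its leaves, so randomization can save at most a polylogarithmic factor in the worst case.

We have not optimized the power of the logarithm. Like earlier protocols based on selectors, ours uses a table that depends only on $n$ and whose existence is proved by the probabilistic method. The bound is near-linear in the label range. The protocol of [10] also handles polynomially large labels in time $\tilde O(|V|^{4/3})$, and we do not settle that variant.

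### Outline and credits

The nodes build $O(\log n)$ successively better transmission schedules. Each schedule defines a distance: the number of times it must be repeated to move information from one node to another. We maintain the invariant that any two nodes at distance two have at least $s$ nodes "between" them. Each step doubles $s$, while increasing the length of the schedule by only an *additive* $\tilde O(n)$. Once $s>n$, no two nodes are at distance two, so one run delivers everything.

The doubling step treats two kinds of region. Where many nodes can already exchange messages in both directions, they coordinate explicitly. Any other region that could violate the invariant turns out to be acyclic after contracting groups of nodes that know one another.

Such a region is crossed using *tickets*. Each time slot is assigned a label, and only nodes a short distance downstream of that label may use the slot. Nodes with many common ancestors thereby share many slots that are free of outside interference. They do not need to know which slots these are.

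Several ingredients have precedents:

- Random transmission tables with geometrically spaced densities come from work on selectors and on the Decay protocol [1, 5, 11].
- Charging delay to the progress of other nodes appears in [3, 5].
- Replaying a sequence of transmissions appears in [10].
- Scheduling by the labels of received rumors appears in [14].

Apart from a Chernoff bound, the only external result we use is the following.

**Network decomposition** (Rozhoň and Ghaffari [13, Theorem 1.2 and Section 2]). *Consider an undirected graph with distinct labels in $[n]$ in the LOCAL model, where in each round every node sends an arbitrary message to each neighbour. In $O(\log^8 n)$ rounds, a deterministic algorithm colours the nodes with $O(\log n)$ colours so that every connected component of every colour class has diameter $O(\log n)$.*

## 2. Schedules

Throughout, $n\ge2$ and $\ell=\lceil\log_2n\rceil+1$.

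A *schedule* is a sequence $\Sigma=(S_1,\dots,S_L)$ of subsets of $V$. It is *installed* if every node knows $L$ and knows which sets contain it. To *run* $\Sigma$, the nodes of $S_i$ transmit everything they know in round $i$, and all other nodes listen.

An edge $(u,v)$ *works* in round $i$ if $u\in S_i$, $v\notin S_i$, and no other in-neighbour of $v$ is in $S_i$. We say that $\Sigma$ *carries $x$ to $y$* if there is a walk from $x$ to $y$, possibly of length zero, whose edges work in strictly increasing rounds.

Let $d_\Sigma(x,y)$ be the least $k$ for which there are nodes $x=x_0,\dots,x_k=y$ such that $\Sigma$ carries each one to the next. It is $\infty$ if there is no such $k$. We use three facts.

**(S1)** The function $d_\Sigma$ satisfies the triangle inequality. Adding rounds before or after $\Sigma$ does not increase it.

**(S2)** If $d_\Sigma(x,z)+d_\Sigma(z,y)\le k$, then $G$ has a walk from $x$ through $z$ to $y$ such that $d_\Sigma(p,q)\le k$ whenever $p$ precedes $q$ on the walk.

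To see this, concatenate the at most $k$ walks given by the definition. Every subwalk of one of them still has edges that work in increasing rounds.

**(S3)** By running an installed $\Sigma$ a total of $k$ times, each node $y$ learns all nodes $x$ with $d_\Sigma(x,y)\le k$. It also learns these distances, and any data that those nodes held at the start.

For this, each node starts with a fresh token containing its label and data. Each receiver records the run in which the token first arrives.

The *round robin* schedule $\mathrm{RR}$ has length $n$, and only node $i$ transmits in round $i$. If $\Sigma$ begins with $\mathrm{RR}$, then $d_\Sigma(u,v)\le1$ for every edge $(u,v)$. The protocol starts with one run of $\mathrm{RR}$, so every node knows its in-neighbours.

A *known family* is a family $\mathcal C$ of disjoint vertex sets with two properties. Each $C\in\mathcal C$ induces a strongly connected subgraph $G[C]$. Each node knows whether it lies in some $C\in\mathcal C$, and if so it knows $G[C]$.

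**Lemma 2.** *Given a known family $\mathcal C$, the nodes can install, without communication, a schedule $\Gamma(\mathcal C)$ of length $2n$ that carries $x$ to $y$ whenever $x$ and $y$ lie in the same member of $\mathcal C$.*

*Proof.* A set $C$ uses the rounds $i$ and $n+i$ for $i\in C$. In the first $|C|$ of these rounds, its nodes transmit one at a time, in order of nonincreasing distance to $\min C$ in $G[C]$. In the other $|C|$ rounds, they transmit in order of nondecreasing distance from $\min C$. Ties are broken by label.

No round has two transmitters. The first half carries every node of $C$ to $\min C$, and the second half carries $\min C$ to every node of $C$. ∎

## 3. Crossing an acyclic region

In this section $\mathcal C$ is a known family, whose members we call *cells*. Each cell *holds* a set of labels, called its *tickets*, and its nodes know this set. A node holds the tickets of its cell. A node in no cell holds no tickets.

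Call $J\subseteq V$ a *region with source $x\in J$* if the following conditions hold.

- **(R1)** The strongly connected components of $G[J]$ are cells.
- **(R2)** Every node of $J$ is reachable from $x$ in $G[J]$.
- **(R3)** If $q$ is reachable from $p$ in $G[J]$, then $q$ holds the ticket $p$.
- **(R4)** If $u$ has an edge into $J$ and holds a ticket belonging to $J$, then $u\in J$.

**Proposition 3.** *In $O(n)$ rounds the nodes can install a schedule $\Theta$ of length $O(n\ell^5)$ such that, for every region $J$ with source $x$, the schedule $\Theta$ carries $x$ to every node of $J$.*

The nodes know neither $J$ nor $x$. One schedule serves all regions at once.

### 3.1 The table

Put $K=2^{16}$ and $M=Kn\ell^2$. A *table* consists of $M$ *slots* $(t_i,Q_i,A_i)$, where $t_i\in[n]$ and $Q_i,A_i\subseteq[n]$.

A *test* is a tuple $(F,F',\lambda,\omega)$ with

$$
\emptyset\ne F\subseteq[n],\qquad F'\subseteq F,\qquad |F'|\ge |F|/2,\qquad \lambda:F'\to[n],\qquad \omega\in[n]\setminus\lambda(F').
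$$

Its *size* is $|F|$. For a set $T\subseteq[n]$, slot $i$ *passes* this test if $t_i\in T$ and, for some $u\in F'$,

$$
Q_i\cap F=\{u\},\qquad \lambda(u)\in A_i,\qquad \omega\notin A_i .
$$

In the application, $F$ is a set of competing senders and $F'$ is its informed part. The map $\lambda$ names the senders' cells, and $\omega$ names the receiver's cell.

A *plan* is a partition of $\{1,\dots,M\}$ into intervals, with one test for each interval. Its size is the sum of the sizes of its tests.

**Lemma 4.** *There is a table with the following property. For every nonempty $T\subseteq[n]$ and every plan of size at most $4|T|$, more than $6|T|$ slots pass the test of their interval.*

*Proof.* Generate the slots independently, making the following independent choices in each slot:

- Choose $t_i$ uniformly in $[n]$.
- Choose $k_i$ uniformly in $\{1,\dots,\ell\}$, and then put each label in $Q_i$ independently with probability $2^{-k_i}$.
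- Put each label in $A_i$ independently with probability $1/2$.

Fix $T$ with $|T|=m$, and fix a test of size $f$. With probability $1/\ell$, the density $q=2^{-k_i}$ lies in $(\frac1{4f},\frac1{2f}]$. In that case $Q_i\cap F$ is a single element of $F'$ with probability

$$
|F'|\,q(1-q)^{f-1}\ \ge\ \frac f2\cdot\frac1{4f}\cdot\frac12=\frac1{16}.
$$

The two conditions on $A_i$ then hold with probability $1/4$. So a slot passes with probability at least $m/(64n\ell)$.

For a fixed plan, the number of passing slots is a sum of independent indicators with mean $\mu\ge Mm/(64n\ell)=1024\,\ell m$. By the Chernoff bound, the probability that this number is at most $6m\le\mu/2$ is at most $e^{-\mu/8}\le2^{-128\ell m}$.

It remains to count plans. For each test in a plan and each $u\in F$, write a record with four entries: the right endpoint of the interval, $u$, $\omega$, and either $\lambda(u)$ or a mark saying that $u\notin F'$. The set of records determines the plan. Hence the number of plans of size at most $4m$ is at most

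$$
\bigl(1+Mn^2(n+1)\bigr)^{4m}\le\bigl(K2^{6\ell}\bigr)^{4m}\le2^{56\ell m},
$$

where we used $\ell\ge2$. There are at most $2^{\ell m}$ sets $T$ of size $m$. The total failure probability is therefore at most $\sum_{m\ge1}2^{-71\ell m}<1$. ∎

All nodes use the lexicographically first such table.

### 3.2 The schedule

For a cell $C$ and a ticket $t$ that it holds, define

$$
P_C(t)=\{w\in C:\ w\text{ has an in-neighbour outside }C\text{ that holds }t\}.
$$

All nodes of $C$ can learn all these sets in $O(n)$ rounds. First the nodes announce their tickets in one run of $\mathrm{RR}$. Then they share what they heard in one run of $\Gamma(\mathcal C)$.

For each nonempty set $P$ of the form $P_C(t)$, list the nodes of $C$ by nondecreasing distance from $P$ in $G[C]$, breaking ties by label. The cell keeps one cyclic pointer into this list. Tickets that give the same set $P$ share the same pointer.

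A *phase* starts with all pointers reset. It consists of $\mathrm{RR}$, then $\Gamma(\mathcal C)$, and then the following two rounds for each slot $i=1,\dots,M$.

- **Outer round.** A node $u$ in a cell $C$ transmits if and only if $C$ holds $t_i$, $u\in Q_i$, and $\min C\in A_i$.
- **Inner round.** In each cell $C$ that holds $t_i$ and has $P_C(t_i)\ne\emptyset$, the node at the pointer for $P_C(t_i)$ transmits. That pointer then advances by one position.

No other node transmits in these two rounds. In particular, only holders of $t_i$ transmit in slot $i$.

Let $\Theta$ consist of $2\ell^3$ phases. Its length is $O(n\ell^5)$. The pointers move independently of what is received, so each node can compute its transmission rounds in advance. Thus $\Theta$ is installed.

For the rest of this section, fix a region $J$ with source $x$. Give $x$ a token at the start of $\Theta$, and call a node *informed* once it has the token. A set is informed if all its nodes are.

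### 3.3 One phase

**Lemma 5.** *Let $X\subseteq J$ be a nonempty union of cells, and let $T\subseteq J$ satisfy $|T|\ge|X|/2$. Suppose that every node of $X$ holds every ticket in $T$. Suppose also that, at the start of a phase, every node of $J\setminus X$ with an edge into $X$ is informed. Then $X$ is informed at the end of the phase.*

*Proof.* Let time $0$ be the moment after the initial $\mathrm{RR}$ and $\Gamma(\mathcal C)$ of the phase. Let time $i$ be the end of slot $i$. Call a cell $W\subseteq X$ *open* if it is not informed at time $0$.

An open cell $W$ does not contain $x$ and has no in-neighbour in $J\setminus X$, since otherwise $\mathrm{RR}$ and $\Gamma(\mathcal C)$ would have informed it. For $w\in W$, let $F_w$ be the set of in-neighbours of $w$ in $X\setminus W$. By (R4) and the hypothesis on $T$,

$$
\text{for every }t\in T,\text{ the in-neighbours of }w\text{ outside }W\text{ that hold }t\text{ are exactly }F_w. \tag{1}
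$$

Consequently $P_W(t)$ is the same set for all $t\in T$, namely $P(W)=\{w\in W:F_w\ne\emptyset\}$. This set is nonempty by (R2).

We next show:

$$
\text{once }P(W)\text{ is informed, any }2|W|\text{ further slots with }t_i\in T\text{ suffice to inform }W. \tag{2}
$$

During that period the pointer for $P(W)$ advances at least $2|W|$ times, so it makes a complete pass through its list from first to last. Whenever this pointer is used, exactly one node of $W$ transmits. The ticket $t$ of that slot satisfies $P_W(t)=P(W)$, whether or not $t\in T$. So no node of $W\setminus P(W)$ has a transmitting in-neighbour outside $W$. Each node of $W\setminus P(W)$ has an in-neighbour earlier in the list, and (2) follows by induction along the list.

Now suppose that $X$ is not informed at time $M$. We construct a plan that contradicts Lemma 4. By (R1), we can fix a topological order of the cells of $J$. Start with $e=M$, and repeat the following steps while $e\ge1$.

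1. Let $W$ be the first cell of $X$ that is not informed at time $e$. This cell is open.
2. Let $w$ be a node of $P(W)$ that is informed last, where a node not informed by time $M$ counts as last. Put $F=F_w$. The nodes of $F$ lie in earlier cells of $X$, so $F$ is informed at time $e$.
3. Let $a\in\{0,\dots,e\}$ be the first time at which at least half of $F$ is informed. Let $F'$ be the part of $F$ that is informed at time $a$.
4. Assign to the interval $\{\max(a,1),\dots,e\}$ the test $(F,F',\lambda,\min W)$, where $\lambda(u)$ is the least label in the cell of $u$. Replace $e$ by $a-1$.

The resulting intervals partition $\{1,\dots,M\}$.

*The plan is small.* Regard nodes that are informed at time $0$ as becoming informed at time $0$. In each iteration, at least half of $F$ becomes informed at a time in $[a,e]$. These time ranges are disjoint, and $F\subseteq X$. So the plan has size at most $2|X|\le4|T|$.

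*No cell is chosen twice.* If $a\ge1$, then at every time up to $a-1$ some node of $F$ is uninformed. Its cell precedes $W$, so no later iteration chooses $W$.

*Few slots pass.* Consider one iteration, and suppose that a slot $i$ with $a<i\le e$ passes its test. In the outer round of that slot, $W$ is silent because $\min W\notin A_i$. By (1), exactly one in-neighbour of $w$ transmits, and this in-neighbour lies in $F'$. So $w$ is informed at time $i$. By the choice of $w$, all of $P(W)$ is then informed.

Every passing slot has its ticket in $T$. By (2), another $2|W|$ passing slots would inform $W$. But $W$ is not informed at time $e$. So at most $2|W|$ slots in $(a,e]$ pass. Counting slot $a$ as well, the interval has at most $2|W|+1\le3|W|$ passing slots.

Since the chosen cells are distinct, at most $3|X|\le6|T|$ slots pass in total. This contradicts Lemma 4. ∎

### 3.4 Finding common tickets

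*Proof of Proposition 3.* For $u\in J$, let $\operatorname{anc}(u)$ be the set of nodes that reach $u$ in $G[J]$, including $u$ itself. Put $\varepsilon=1/(2\ell)$ and define

$$
\begin{aligned}
\alpha(u)&=\bigl\lfloor\log_{1+\varepsilon}|\operatorname{anc}(u)|\bigr\rfloor,\\
Y(u)&=\{w\in\operatorname{anc}(u):\alpha(w)=\alpha(u)\},\\
\beta(u)&=\bigl\lfloor\log_2|Y(u)|\bigr\rfloor,\\
\operatorname{rank}(u)&=\ell\,\alpha(u)+\beta(u)+1 .
\end{aligned}
$$

Since $(1+\varepsilon)^{2\ell}\ge2$, we have $0\le\alpha(u)<2\ell^2$. Also $0\le\beta(u)<\ell$. So ranks lie in $\{1,\dots,2\ell^3\}$, and the rank determines both $\alpha$ and $\beta$.

If $u\in\operatorname{anc}(v)$, then either $\alpha(u)<\alpha(v)$, or $\alpha(u)=\alpha(v)$ and $Y(u)\subseteq Y(v)$. In both cases $\operatorname{rank}(u)\le\operatorname{rank}(v)$. In particular, rank is constant on each cell of $J$.

We show by induction on $k$ that every node of rank $k$ is informed after phase $k$. Let $v$ have rank $k$, and put

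$$
X=\{u\in\operatorname{anc}(v):\operatorname{rank}(u)=k\}.
$$

This is a union of cells, and it contains $v$. A node of $J\setminus X$ with an edge into $X$ has rank less than $k$, so it is informed before phase $k$. To apply Lemma 5, it remains to find $T$.

Every $u\in X$ satisfies $Y(u)\subseteq Y(v)$ and $|Y(u)|\ge2^{\beta(v)}>|Y(v)|/2$. By averaging, for every nonempty $X'\subseteq X$, some element of $Y(v)$ belongs to $Y(u)$ for more than half of the nodes $u\in X'$. Choosing greedily, we obtain $w_1,\dots,w_h\in Y(v)$ with $h\le\ell$ such that every node of $X$ has some $w_j$ as an ancestor. Put

$$
T=\bigcap_{j=1}^h\operatorname{anc}(w_j).
$$

Then $T\subseteq\operatorname{anc}(u)$ for every $u\in X$. By (R3), every node of $X$ holds every ticket in $T$.

Finally, $\operatorname{anc}(w_j)\subseteq\operatorname{anc}(v)$ and $\alpha(w_j)=\alpha(v)$. Hence $\operatorname{anc}(w_j)$ misses at most an $\varepsilon$-fraction of $\operatorname{anc}(v)$. Therefore

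$$
|T|\ge(1-\ell\varepsilon)\,|\operatorname{anc}(v)|=\tfrac12|\operatorname{anc}(v)|\ge\tfrac12|X|.
$$

By Lemma 5, $v$ is informed after phase $k$. ∎

## 4. Improving a schedule

For a schedule $\Sigma$, define

$$
Z^\Sigma_r(x,y)=\{z\in V:\ d_\Sigma(x,z)\le r\ \text{ and }\ d_\Sigma(z,y)\le r\}.
$$

Call $\Sigma$ *$(s,b)$-thick* if it begins with $\mathrm{RR}$ and

$$
d_\Sigma(x,y)=2\quad\Longrightarrow\quad|Z^\Sigma_b(x,y)|\ge s .
$$

**Proposition 6.** *Let $s\ge1$ and $b\ge2$ be integers known to all nodes, and let $\Sigma$ be an installed $(s,b)$-thick schedule of length $L$. In $O(bL\ell^8)$ rounds, the nodes can install a $(2s,b+17)$-thick schedule $\Sigma^+$ of length $L+O(n\ell^5)$.*

Throughout this section, write $d=d_\Sigma$ and

$$
\rho(u,v)=\max\{d(u,v),\,d(v,u)\}.
$$

The function $\rho$ is symmetric and satisfies the triangle inequality. It may take the value $\infty$.

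Let $H_r$ be the undirected graph on $V$ that joins distinct nodes $u,v$ when $\rho(u,v)\le r$. Using (S3) twice, each node learns its neighbours in $H_r$ and its $\rho$-distances to them. The first $r$ runs of $\Sigma$ measure distances, and the next $r$ runs report these measurements. After that, $r$ runs of $\Sigma$ simulate one LOCAL round on $H_r$.

### 4.1 Cells

A *cell* is now a connected component of $H_{4b}$ in which every two nodes have $\rho$-distance at most $2b$. Let $\mathcal C$ be the family of cells.

**Lemma 7.** *In $O(bL)$ rounds, $\mathcal C$ can be made a known family.*

*Proof.* Let $u,v$ lie in a cell. Then $d(u,v)+d(v,u)\le4b$. By (S2), there is a closed walk from $u$ through $v$ on which every node $w$ has $\rho(u,w)\le4b$. This walk stays in the cell. So every cell induces a strongly connected subgraph.

A cell is a clique of $H_{4b}$. In one LOCAL round on $H_{4b}$, let each node send its list of $H_{4b}$-neighbours, its $\rho$-distances to them, and its in-neighbours in $G$. Each node can then decide whether its component is a cell. If it is, the node also knows the subgraph of $G$ that the cell induces. ∎

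**Lemma 8.** *If $v$ lies in no cell, then at least $2s$ nodes $z$ satisfy $\rho(v,z)\le13b$.*

*Proof.* We first find nodes $p,q$ with

$$
2b<\rho(p,q)\le6b,\qquad\rho(v,p)\le6b,\qquad\rho(v,q)\le6b .
$$

Suppose that the component of $v$ in $H_{4b}$ has a node at $\rho$-distance more than $2b$ from $v$. Follow a path of $H_{4b}$ from $v$ to it, and let $u$ be the first such node on the path. Then $\rho(v,u)\le6b$, and we take $\{p,q\}=\{v,u\}$.

Otherwise the whole component lies within $\rho$-distance $2b$ of $v$. Since it is not a cell, it contains two nodes $p,q$ with $2b<\rho(p,q)\le4b$.

Name the pair so that $k=d(p,q)>2b$. Let $p=p_0,\dots,p_k=q$ be a shortest sequence as in the definition of $d$. Then $d(p_0,p_2)=d(p_{k-2},p_k)=2$. By thickness, each of the sets

$$
Z^\Sigma_b(p_0,p_2)\qquad\text{and}\qquad Z^\Sigma_b(p_{k-2},p_k)
$$

has at least $s$ elements. They are disjoint, because a common element would give $d(p,q)\le2b$.

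Every $z$ in their union has $d(p,z)\le k+b\le7b$ and $d(z,q)\le7b$. Hence $d(v,z)\le13b$ and $d(z,v)\le13b$. ∎

### 4.2 Nodes outside cells

**Lemma 9.** *In $O(bL\ell^8)$ rounds, the nodes can install a schedule $\Lambda$ of length $O(n\ell)$ that carries $v$ to $z$ whenever $\rho(v,z)\le13b$.*

*Proof.* Simulate the network decomposition algorithm on $H_{52b}$. For each connected component $D$ of a colour class, put

$$
D^+=\{z:\rho(z,u)\le26b\text{ for some }u\in D\}.
$$

Distinct components of one colour are not adjacent in $H_{52b}$, so their sets $D^+$ are disjoint.

Each $D^+$ has diameter $O(\ell)$ in $H_{52b}$. So in $O(\ell)$ further LOCAL rounds, its nodes learn $G[D^+]$. For each colour, the strongly connected components of the graphs $G[D^+]$ now form a known family. Let $\Lambda$ be the concatenation, over the $O(\ell)$ colours, of the schedules given by Lemma 2.

Suppose that $\rho(v,z)\le13b$, and let $D$ be the component containing $v$. By (S2), there is a closed walk from $v$ through $z$ whose nodes are all within $\rho$-distance $26b$ of $v$. So $v$ and $z$ lie in the same strongly connected component of $G[D^+]$, and $\Lambda$ carries $v$ to $z$. ∎

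### 4.3 The new schedule

Let $\Sigma'$ be $\Sigma$ followed by $\Gamma(\mathcal C)$, and write $d'=d_{\Sigma'}$. Assign tickets by the rule

$$
\text{a cell }C\text{ holds }t\in V\quad\Longleftrightarrow\quad d'(t,u)\le5\text{ for some }u\in C .
$$

The cells learn their tickets by running $\Sigma'$ five times and then running $\Gamma(\mathcal C)$. Any two nodes of a cell have $d'$-distance at most $1$. Hence

$$
u\text{ holds }t\quad\Longrightarrow\quad d'(t,u)\le6. \tag{3}
$$

Let $\Theta$ be the schedule of Proposition 3 for these cells and tickets. Define $\Sigma^+$ as the concatenation

$$
\Sigma^+=\Sigma,\ \Gamma(\mathcal C),\ \Lambda,\ \Theta .
$$

It contains $\Sigma$ only once, so its length is $L+O(n\ell^5)$. Since $L\ge n$, installing it takes $O(bL\ell^8)$ rounds. Write $d^+=d_{\Sigma^+}$. By (S1), we have $d^+\le d'\le d$.

### 4.4 Proof that the new schedule is thick

Suppose that $\Sigma^+$ is not $(2s,b+17)$-thick. Then there are nodes $x,y$ such that, writing $Z_r=Z_r^{\Sigma^+}(x,y)$,

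$$
d^+(x,y)=2\qquad\text{and}\qquad|Z_{b+17}|<2s. \tag{4}
$$

We will find a region with source $x$ that contains $y$.

**Claim A.** *Every node of $Z_{17}$ lies in a cell.*

Suppose that $v\in Z_{17}$ lies in no cell. By Lemmas 8 and 9, at least $2s$ nodes $z$ satisfy $d^+(v,z)\le1$ and $d^+(z,v)\le1$. They all lie in $Z_{18}\subseteq Z_{b+17}$, contrary to (4).

**Claim B.** *If a walk from $p$ to $q$ lies in $Z_{17}$, then $d'(p,q)\le5$ and $d(p,q)\le4b$.*

Moving forward along the walk, try to choose three nodes:

- $p_1$, the first node with $d(p,p_1)\ge2$;
- $p_2$, the first node after $p_1$ that is outside the cell of $p_1$ (this cell exists by Claim A);
- $p_3$, the first node after $p_2$ with $d(p_2,p_3)\ge2$.

Every edge has $d$-length at most $1$. So $d(p,p_1)=2$ if $p_1$ exists, and $d(p_2,p_3)=2$ if $p_3$ exists. If $p_2$ exists, its predecessor on the walk lies in the cell of $p_1$, which gives

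$$
d(p_1,p_2)\le2b+1\qquad\text{and}\qquad d'(p_1,p_2)\le2 .
$$

Suppose that all three nodes exist. By thickness, the sets $Z_b^\Sigma(p,p_1)$ and $Z_b^\Sigma(p_2,p_3)$ each have at least $s$ elements. Both sets lie in $Z_{b+17}$, because the walk lies in $Z_{17}$ and $d^+\le d$. By (4), they share a node $z$. Then

$$
d(p_2,p_1)\le d(p_2,z)+d(z,p_1)\le2b .
$$

Thus $\rho(p_1,p_2)\le2b+1\le4b$, so $p_1$ and $p_2$ lie in the same component of $H_{4b}$. This contradicts the choice of $p_2$.

So one of the three choices fails, and there are three cases.

- If $p_1$ does not exist, then $d'(p,q)\le d(p,q)\le1$.
- If $p_1$ exists but $p_2$ does not, then $q$ is in the cell of $p_1$. So $d'(p,q)\le3$ and $d(p,q)\le2b+2$.
- If $p_2$ exists but $p_3$ does not, then $d(p_2,q)\le1$. So $d'(p,q)\le2+2+1=5$ and $d(p,q)\le2+(2b+1)+1=2b+4$.

Since $b\ge2$, we have $2b+4\le4b$. This proves Claim B.

Now define

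$$
J=\{z:\ d'(x,z)\le5\ \text{ and }\ d'(z,y)\le5\}\ \subseteq\ Z_5 .
$$

By (4) and (S2), some walk from $x$ to $y$ lies in $Z_2$. Claim B gives $d'(x,y)\le5$. So $x,y\in J$.

**Claim C.** *If $d'(x,z)+d'(z,y)\le17$, then some walk from $x$ through $z$ to $y$ lies in $J$. In particular, $z\in J$.*

Take the walk given by (S2) for $\Sigma'$. Since $d^+\le d'$, it lies in $Z_{17}$. For any node $w$ on it, apply Claim B to the part from $x$ to $w$ and to the part from $w$ to $y$. This shows that $w\in J$.

We can now check that $J$ is a region with source $x$.

**(R1).** Every $z\in J$ lies in a cell, by Claim A. Any node $u$ of that cell has $d'(x,u)+d'(u,y)\le12$, so $u\in J$ by Claim C. Thus $J$ is a union of cells, and each cell is strongly connected. If $p$ and $q$ reach each other in $G[J]$, then Claim B gives $\rho(p,q)\le4b$, so they lie in the same cell.

**(R2).** Every $z\in J$ has $d'(x,z)+d'(z,y)\le10$. Claim C gives a walk from $x$ to $z$ inside $J$.

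**(R3).** If $p$ reaches $q$ in $G[J]$, then $d'(p,q)\le5$ by Claim B. So the cell of $q$ holds $p$.

**(R4).** Suppose that $u$ holds a ticket $t\in J$ and has an edge to some $w\in J$. By (3),

$$
d'(x,u)\le d'(x,t)+d'(t,u)\le11,\qquad d'(u,y)\le1+d'(w,y)\le6 .
$$

Claim C gives $u\in J$.

By Proposition 3, $\Theta$ carries $x$ to $y$. Hence $d^+(x,y)\le1$, contradicting (4). This proves Proposition 6. ∎

## 5. Proof of Theorem 1

The schedule $\Sigma_0=\mathrm{RR}$ is $(1,2)$-thick, because $d_{\Sigma_0}(x,y)=2$ implies $x\in Z^{\Sigma_0}_2(x,y)$.

Apply Proposition 6 a total of $\ell$ times. This installs schedules $\Sigma_1,\dots,\Sigma_\ell$, where $\Sigma_j$ is $(2^j,\,2+17j)$-thick. Each has length $O(n\ell^6)$.

In every application, $b=O(\ell)$ and $L=O(n\ell^6)$. So one application takes $O(n\ell^{15})$ rounds, and all of them together take $O(n\ell^{16})$ rounds. Each subroutine and each schedule is padded with silent rounds to a length that depends only on $n$ and $j$. This keeps the nodes synchronized.

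Since $2^\ell>|V|$, the thickness of $\Sigma_\ell$ implies that no pair of nodes has $d_{\Sigma_\ell}$-distance exactly $2$. Then no pair has a finite distance greater than $2$ either, because the first two steps of a shortest sequence would give a pair at distance $2$.

If $y$ is reachable from $x$ in $G$, then $d_{\Sigma_\ell}(x,y)$ is finite, because $\Sigma_\ell$ begins with $\mathrm{RR}$. It is therefore at most $1$. One final run of $\Sigma_\ell$ delivers the rumor of $x$ to $y$, for all such pairs at once. ∎
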